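\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\tail}{\operatorname{tail}}

\title{Deterministic Fourier sampling for sparsity recovery\\ with nearly linearly many measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every large signal length $n$ and every sparsity level $k$, we explicitly choose $k\exp(O((\log\log n)^5))$ rows of the discrete Fourier matrix from which $\ell_1$ minimization stably recovers all $k$-sparse signals. The error obeys the $\ell_2/\ell_1$ bound known for random rows. From the same samples, a deterministic algorithm achieves an $\ell_1/\ell_1$ bound in $k\exp(O((\log\log n)^5))$ arithmetic operations. To our knowledge, all earlier deterministic guarantees of either kind for the discrete Fourier transform required order $k^2$ samples or more. The results are unconditional, and $n$ may be prime. The main tool is a randomness extractor built only from reductions modulo integers, whose buckets can be measured with few Fourier samples.
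\end{abstract}

\noindent\textbf{Key words.} compressive sensing, deterministic sampling, partial Fourier matrices, sparse Fourier transform, randomness extractors

\smallskip
\noindent\textbf{AMS subject classifications.} 94A12, 65T50, 68Q87, 90C25

\section{Introduction}\label{sec:intro}

Compressive sensing recovers a signal with few significant entries from a small number of linear measurements. In its founding example \cite{CRT}, and in the standard model of magnetic resonance imaging (MRI), the measurements are Fourier coefficients:
\begin{equation}\label{eq:model}
y=F_\Omega x+w .
\end{equation}
Here $x\in\C^n$ is the signal, $w$ is noise, and $F_\Omega$ consists of the $m$ rows of the discrete Fourier matrix listed in $\Omega$. The hardware fixes the transform, and the designer chooses only $\Omega$. With high probability, a random choice of $k(\log n)^{O(1)}$ rows lets $\ell_1$ minimization stably recover all $k$-sparse signals \cite{RV}. No efficient method is known for confirming that a particular draw is this good.

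Tang and Nehorai \cite{TN} approached the design of such systems through computable error bounds, with MRI sampling as an intended application. They bound the $\ell_\infty$ norm of the error by goodness measures that reduce to linear or second-order cone programs. Like the condition of Juditsky and Nemirovski \cite{JN}, these measures certify only $k=O(\sqrt m)$. The $\ell_1$-constrained minimal singular value, which is also considered in \cite{TN}, has no such limit, but no efficient way to compute it is known. For general matrices, closely related quantities are hard to compute or approximate \cite{TP,Bh}.

A satisfactory solution of the Fourier design problem should
\begin{enumerate}
\item produce $\Omega$ quickly and without randomness;
\item guarantee stable recovery of all signals, with $m$ close to $k$;
\item come with a recovery algorithm whose cost is also close to $k$.
\end{enumerate}
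We meet all three requirements up to a factor $\exp(O((\log\log n)^5))$.

Our first result, Theorem~\ref{thm:main}, is an explicit $\Omega$ for which Basis Pursuit satisfies the $\ell_2/\ell_1$ error bound. It certifies sparsity $k=m^{1-o(1)}$ whenever $k\ge\exp((\log\log n)^6)$. Our second result, Theorem~\ref{thm:fast}, is a deterministic sparse Fourier transform that runs in nearly linear time in $k$. Both rest on a relaxation of the $\ell_\infty$ criterion in which we bound the $j$th largest entry of the error. The relative accuracy then improves from about $1/\sqrt m$ to about $1/\sqrt{jm}$, and summing over dyadic $j$ gives an $\ell_2$ bound. To obtain this accuracy we split the signal into about $j$ buckets, using a small family of hash functions whose buckets can all be measured in the Fourier domain. This family, given in Theorem~\ref{thm:hash}, is the main new ingredient.

The closest earlier work falls into three groups. For the discrete Fourier transform, randomized algorithms run in time $k(\log n)^{O(1)}$ and succeed on each fixed signal with good probability \cite{HIKP}. The deterministic algorithms of Iwen \cite{Iw}, of Merhi, Zhang, Iwen and Christlieb \cite{MZIC}, and of Li and Nakos \cite{LN} use $k^2(\log n)^{O(1)}$ samples. Prony's method needs only $2k$ samples, but it is not stable. We know of no earlier deterministic choice of Fourier rows with a subquadratic stable guarantee.

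For the Walsh--Hadamard transform, Cheraghchi and Indyk \cite{CI} obtained deterministic time $k^{1+\alpha}(\log n)^{O(1)}$ for each fixed $\alpha>0$. Their plan of measuring the buckets of a pseudorandom hash family in the transform domain is the one we follow. They use linear maps over $\mathbb F_2$, and so depend on the many subgroups of $\mathbb F_2^{\log_2 n}$. A cyclic group may have no nontrivial proper subgroup at all.

When the matrix can be chosen freely, Indyk \cite{In} showed how extractors give nearly linearly many measurements, and expanders give stable $\ell_1$ recovery \cite{BGIKS}. Explicit matrices with the restricted isometry property beyond $\sqrt m$ were first found in \cite{BDFKK}, and K\"ummerle and Mixon \cite{KM} recently reached $k=m^{2/3-o(1)}$. We do not prove that property for our matrices.

Our construction borrows several ideas. The choice of moduli follows Trevisan's extractor \cite{Tr}, which is based on the Nisan--Wigderson generator \cite{NW}, with the weak designs of \cite{RRV}. The analysis uses the collision count behind Gallagher's larger sieve \cite{Ga}, a moment argument like the one behind Chang's lemma \cite{Ch}, and repeated extraction as in \cite{WZ}. Passing between moduli by a smooth window is standard in nonuniform fast Fourier transforms \cite{Be}, and a similar filtering step appears in \cite{MZIC}. Within one bucket we use Chinese remaindering and medians as in \cite{Iw}.

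Section~\ref{sec:model} fixes notation. Section~\ref{sec:bounds} states the entrywise estimate and derives the bounds for Basis Pursuit. Section~\ref{sec:construction} constructs the sampling pattern, Section~\ref{sec:fast} gives the fast algorithm, and Section~\ref{sec:conclusions} concludes. The longer proofs are in Section~\ref{sec:proofs}.

\section{Notations, Measurement Model, and Recovery Algorithms}\label{sec:model}

Vectors in $\C^n$ are indexed by $\Z_n$. We write $z_{(j)}$ for the $j$th largest modulus of an entry of $z$, and $\|z\|_0$ for the number of nonzero entries. The restriction of $z$ to a set $S$ is $z_S$. The $\ell_p$ norm of the $k$ largest entries is $\|z\|_{k,p}$, and
\[
\tail_k(z)=\|z\|_1-\|z\|_{k,1}.
\]
The map $H_k$ keeps the $k$ largest entries of a vector and sets the others to zero, with ties broken by index.

Put $\e(\theta)=\exp(2\pi i\theta)$. A \emph{sampling pattern} $\Omega$ is a list of $m$ elements of $\Z_n$, and
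\[
F_\Omega z=\Big(\sum_{f\in\Z_n}z_f\,\e(\xi f/n)\Big)_{\xi\in\Omega}.
\]
As in random sampling with replacement, a frequency may be listed more than once. Repetitions affect only the weighting of the noise. The matrix $A=F_\Omega/\sqrt m$ has unit columns.

Given the data \eqref{eq:model} and a bound $\varepsilon\ge\|w\|_2$, Basis Pursuit returns a solution $\hat x$ of
\begin{equation}\label{eq:bp}
\min_{v\in\C^n}\|v\|_1\quad\text{subject to}\quad\|y-F_\Omega v\|_2\le\varepsilon .
\end{equation}
The $\ell_1$-constrained minimal singular value \cite{TN} is
\[
\rho_s(A)=\min\{\|Az\|_2:\ \|z\|_2=1,\ \|z\|_1^2\le s\}.
\]

Throughout, $a\ge1$ is a fixed integer that sets the numerical accuracy, and $n$ is larger than a constant depending on $a$. We put
\[
L=\lceil\log_2n\rceil,\qquad\lambda=\lceil\log_2L\rceil,\qquad K=\exp\big(C(\log\log n)^5\big).
\]
The constant $C$ depends only on $a$ and may change from one occurrence of $K$ to the next. All algorithms are deterministic. Arithmetic operations, comparisons and evaluations of $\e(\cdot)$ have unit cost, and sparse vectors are stored as lists of their nonzero entries. Distances between probability distributions are in total variation.

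\section{Performance Bounds on the Recovery Errors}\label{sec:bounds}

We begin with an $\ell_\infty$ bound that is allowed $j-1$ exceptions. The pattern and the algorithm are described in Section~\ref{sec:construction}, and the proof is in Section~\ref{pf:entry}.

\begin{proposition}\label{pro:entry}
Let $1\le j\le n$ be an integer and let $j\le s\le n^2$. In $Ks^2/j$ operations one can compute a pattern $\Omega(j,s)$, of length at most $Ks^2/j$, with the following property. Let $x,x^0\in\C^n$ and $w$ be arbitrary, and put
\[
z=x-x^0,\qquad D=\|z\|_1+\|w\|_2+n^{-a}\|x\|_1 .
\]
From $y=F_{\Omega(j,s)}x+w$ and $x^0$ one can compute, in $K(s+\|x^0\|_0)s/j$ operations, a vector $u$ such that
\[
|u_f-z_f|\le D/s\quad\text{for all but at most $j-1$ indices $f$.}
\]
If $y=0$ and $x^0=0$, then $u=0$.
\end{proposition}

\begin{corollary}\label{cor:entry}
Every $z\in\C^n$ satisfies $z_{(j)}\le\big(2\|z\|_1+\|F_{\Omega(j,s)}z\|_2\big)/s$.
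\end{corollary}

\begin{proof}
Take $x=z$, $x^0=0$ and $w=-F_{\Omega(j,s)}z$. Then $y=0$, so $u=0$.
\end{proof}

The case $j=1$ is the square-root regime of \cite{JN,TN}. Our pattern uses all dyadic values of $j$.

\begin{definition}\label{def:pattern}
Let $1\le k\le n/2$, and let $J$ be the largest power of two not exceeding $k$. The \emph{scales} are the numbers $j=1,2,4,\dots,J$, of which there are at most $L$. Put
\[
s_j=16\sqrt{Ljk},\qquad s_j'=128Lj .
\]
The pattern $\Omega_k$ is the concatenation of $\Omega(j,s_j)$ and $\Omega(j,s_j')$ over all scales.
\end{definition}

The parts $\Omega(j,s_j')$ are needed only in Section~\ref{sec:fast}.

\begin{theorem}\label{thm:main}
The pattern $\Omega=\Omega_k$ has length $m\le Kk$ and is computed in $Kk$ operations. It satisfies
\begin{equation}\label{eq:main}
4\sqrt k\,\|z\|_2\le\|z\|_1+\|F_\Omega z\|_2\qquad\text{for all }z\in\C^n .
\end{equation}
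Consequently $\rho_{4k}(A)\ge2\sqrt{k/m}$. Moreover, for every $x\in\C^n$ and every $w$ with $\|w\|_2\le\varepsilon$, each solution of \eqref{eq:bp} obeys
\begin{equation}\label{eq:bperror}
\|\hat x-x\|_2\le\frac{\tail_k(x)+\varepsilon}{\sqrt k}.
\end{equation}
\end{theorem}

\begin{proof}
The length and the cost follow from Proposition~\ref{pro:entry}, because $s_j^2/j=256Lk$ and $(s_j')^2/j=O(L^2k)$.

Put $D=2\|z\|_1+\|F_\Omega z\|_2$. Corollary~\ref{cor:entry} gives $z_{(j)}\le D/s_j$ at every scale. Since $J>k/2$ and $n$ is large, $s_J\ge128k$. Hence
\[
\sum_{i<2J}z_{(i)}^2\le\sum_{\text{scales }j}j\,z_{(j)}^2\le\frac{D^2}{256k},
\qquad
\sum_{i\ge2J}z_{(i)}^2\le z_{(J)}\|z\|_1\le\frac{D}{128k}\cdot\frac D2 .
\]
So $8\sqrt k\|z\|_2\le D$, which implies \eqref{eq:main}. If $\|z\|_1\le2\sqrt k\|z\|_2$, then \eqref{eq:main} gives $\|F_\Omega z\|_2\ge2\sqrt k\|z\|_2$. This is the bound on $\rho_{4k}(A)$.

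Now let $z=\hat x-x$, and let $S$ index the $k$ largest entries of $x$. Both $x$ and $\hat x$ are feasible, so $\|F_\Omega z\|_2\le2\varepsilon$. From $\|x+z\|_1\le\|x\|_1$ we get $\|z_{S^c}\|_1\le\|z_S\|_1+2\tail_k(x)$, and therefore $\|z\|_1\le2\sqrt k\|z\|_2+2\tail_k(x)$. Substituting these two bounds in \eqref{eq:main} gives \eqref{eq:bperror}.
\end{proof}

In particular, every $k$-sparse signal is recovered exactly from noise-free data. If each sample is perturbed by at most $\eta$, we may take $\varepsilon=\eta\sqrt m$, and the noise contributes at most $K\eta$ to \eqref{eq:bperror}.

Taking $k$ of order $n/K$ and applying \eqref{eq:main} to the kernel of $F_\Omega$ gives an explicit set of at least $n/2$ characters of $\Z_n$ on whose span the normalized $L^1$ and $L^2$ norms differ by a factor of at most $K$. This is a deterministic counterpart, with a larger factor, of the random selection theorems of Bourgain and Talagrand (see \cite{Ta}).

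\section{Construction and Computation of the Sampling Pattern}\label{sec:construction}

Folding a signal modulo $Q$ corresponds to sampling its Fourier transform at the multiples of $1/Q$. A smooth window lets us interpolate these samples from the multiples of $1/n$, even when $Q$ does not divide $n$. Each window multiplies the number of samples by a power of $\log n$, so we need hash functions that use few reductions. By the Chinese remainder theorem, however, reductions modulo many different primes count as a single reduction modulo their product.

\subsection{Choice of the Moduli}\label{sec:moduli}

For integers $1\le b\le500\lambda^2$ and $1\le d\le L$ we define a family $\cQ(b,d)$ of moduli, indexed by the bit arrays $\zeta\in\{0,1\}^{b\times b}$.

Put $P=2^bL^3$. By Chebyshev's estimate, the number of primes up to $P$ is at least a constant times $P/\log P$. The range $[1,P]$ is covered by $O(L\log P)$ intervals of the form $[v,(1+1/L)v]$, and $\log P=O(\lambda^2)$. Hence one of these intervals contains at least $2^bL$ primes not exceeding $P$. Its length forces $v\ge2^b$. From these primes choose disjoint pools $\cP_1,\dots,\cP_d$, each of size $2^b$.

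Next choose sets $I_1,\dots,I_d\subset\{1,\dots,b\}^2$, each the graph of a function from $\{1,\dots,b\}$ to itself, such that
\begin{equation}\label{eq:design}
\sum_{i'<i}2^{|I_i\cap I_{i'}|}\le3d\qquad\text{for every }i.
\end{equation}
They can be chosen one at a time by trying all $b^b$ functions, since for a random $I_i$ each term has mean $(1+1/b)^b<3$. Label the primes of $\cP_i$ by strings of $b$ bits, and let $p_i(\zeta)$ be the prime labeled by the restriction of $\zeta$ to $I_i$. The modulus indexed by $\zeta$ is
\[
Q=p_1(\zeta)p_2(\zeta)\cdots p_d(\zeta).
\]
Drawing $Q$ from $\cQ(b,d)$ means choosing $\zeta$ uniformly. Every member of the family lies between $2^{bd}$ and $P^d$, and any two members differ by a factor of at most $(1+1/L)^d<3$. From \eqref{eq:design} we obtain the following property.

\begin{quote}
$(\ast)$ Fix $i$ and the bits of $\zeta$ outside $I_i$. As the remaining bits vary, $p_i(\zeta)$ runs once through $\cP_i$, while $p_1(\zeta)\cdots p_{i-1}(\zeta)$ always divides one fixed integer $M\le P^{3d}$ that is coprime to every prime in $\cP_i$.
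\end{quote}
Indeed, $p_{i'}(\zeta)$ takes $2^{|I_i\cap I_{i'}|}$ values, and we let $M$ be the product of all these values over $i'<i$.

One such reduction need not produce a uniform distribution. For example, the squares occupy only about a $2^{-d}$ fraction of the classes modulo $Q$. We therefore reduce twice. The first reduction makes the distribution dense, and the second makes it nearly uniform. The next two lemmas are proved in Sections~\ref{pf:dense} and~\ref{pf:uniform}.

\begin{lemma}\label{lem:dense}
Let $X$ take values in $n$ consecutive integers, with all point masses at most $2^{-4000\lambda^2d}$, where $1\le d\le L$. Draw $Q$ from $\cQ(500\lambda^2,d)$. On average over $Q$, the law of $X\bmod Q$ is within $2/L$ of a distribution on $\Z_Q$ whose point masses are at most $2^{9\lambda d}/Q$.
\end{lemma}

\begin{lemma}\label{lem:uniform}
Let $1\le r\le L$ and $Q\ge2^{54\lambda r}$ be integers. Let $X$ take values in $Q$ consecutive integers, with all point masses at most $2^r/Q$. Draw $Q'$ from $\cQ(6\lambda,r)$. On average over $Q'$, the law of $X\bmod Q'$ is within $2/L$ of the uniform distribution on $\Z_{Q'}$.
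\end{lemma}

\subsection{Construction of the Hash Functions}\label{sec:hash}

Let $\mu=(a+4)L$. Let $\varphi$ be the convolution of the indicator function of $[\frac1{2L},1-\frac1{2L}]$ with $\mu$ copies of the uniform density on $[-\frac1{2L\mu},\frac1{2L\mu}]$. This spline takes values in $[0,1]$, vanishes outside $(0,1)$, and equals $1$ on $[\frac1L,1-\frac1L]$. For a modulus $M$ and a \emph{shift} $c\in\{0,\frac1L,\dots,\frac{L-1}L\}$, let $[t]_{M,c}$ be the integer in $[cM,(c+1)M)$ that is congruent to $t$ modulo $M$. Define the window
\[
\varphi_{M,c}(t)=\varphi\big([t]_{M,c}/M-c\big).
\]

Given $1\le j\le n$, start with $j_1=j$. As long as $j_\nu\ge2^{4000\lambda^2}$, put
\begin{equation}\label{eq:stages}
d_\nu=\Big\lfloor\frac{\log_2j_\nu}{4000\lambda^2}\Big\rfloor,\qquad
B_\nu=\min\cQ(6\lambda,9\lambda d_\nu),\qquad
j_{\nu+1}=\frac{j_\nu}{3LB_\nu}.
\end{equation}
Let $R\ge0$ be the number of these stages, and let $B=B_1\cdots B_R$. A \emph{seed} $\sigma$ consists of shifts $c_0,\dots,c_R$ and, for each stage, two bit arrays selecting
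\[
Q_\nu\in\cQ(500\lambda^2,d_\nu),\qquad Q_\nu'\in\cQ(6\lambda,9\lambda d_\nu).
\]
Let $\cS$ be the set of all seeds. For $\sigma\in\cS$ put $G_\sigma=\prod_{\nu}\Z_{Q_\nu'}$. For $f\in\Z_n$ write $t=t_\sigma(f)=[f]_{n,c_0}$, and define the hash value and the weight of $f$ by
\begin{equation}\label{eq:hash}
h_\sigma(f)=\big([t]_{Q_\nu,c_\nu}\bmod Q_\nu'\big)_{\nu=1}^R\in G_\sigma,
\qquad
\psi_\sigma(f)=\varphi_{n,c_0}(f)\prod_{\nu=1}^R\varphi_{Q_\nu,c_\nu}(t).
\end{equation}
The following theorem is proved in Section~\ref{pf:hash}.

\begin{theorem}\label{thm:hash}
For every $1\le j\le n$, the family \eqref{eq:hash} has the following properties:
\begin{enumerate}
\item $|\cS|\le K$ and $j/K\le B\le|G_\sigma|\le j$. The family can be set up, and evaluated at any index, in $K$ operations.
\item For every $f$, we have $\psi_\sigma(f)=1$ for at least $9/10$ of the seeds.
\item If $X$ is uniform on a set of at least $j$ indices, then on average over $\sigma$ the law of $h_\sigma(X)$ is within $1/10$ of the uniform distribution on $G_\sigma$.
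\item There is an integer $V\le K$ with the following property. For every seed $\sigma$, character $\chi$ of $G_\sigma$ and real $\alpha$, one can compute in $K$ operations frequencies $\xi_1,\dots,\xi_V\in\Z_n$ and coefficients $|\gamma_i|\le1$ such that
\[
\Big|\psi_\sigma(f)\,\chi(h_\sigma(f))\,\e(\alpha t_\sigma(f))-\sum_{i=1}^V\gamma_i\,\e(\xi_if/n)\Big|\le n^{-a-3}\qquad\text{for all }f\in\Z_n .
\]
\end{enumerate}
\end{theorem}

Property 3 says that the family is a strong extractor. Property 4 says that its buckets can be measured in the Fourier domain.

\subsection{Computation of the Pattern and the Estimate}\label{sec:estimate}

We now describe the objects in Proposition~\ref{pro:entry}. Take the family above and put
\[
T=\lceil600LVs/B\rceil .
\]
Let $p$ range over the $T$ smallest primes greater than $T$, and let $\ell$ range over the first $L$ primes. For each triple $(\sigma,p,\ell)$, the \emph{table} of a vector $z$ is the function on $G_\sigma\times\Z_p\times\Z_\ell$ given by
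\begin{equation}\label{eq:table}
Y^z_{\sigma,p,\ell}(g,q,v)=\sum\big\{\psi_\sigma(f)z_f:\ h_\sigma(f)=g,\ t_\sigma(f)\equiv q\ (\mathrm{mod}\ p),\ t_\sigma(f)\equiv v\ (\mathrm{mod}\ \ell)\big\}.
\end{equation}
Each Fourier coefficient of this table has the form $\sum_fz_f\psi_\sigma(f)\chi(h_\sigma(f))\e(\alpha t_\sigma(f))$. By property 4, it is within $n^{-a-3}\|z\|_1$ of a linear combination of $V$ Fourier samples of $z$. The pattern $\Omega(j,s)$ lists these $V$ frequencies separately for every Fourier coefficient of every table.

The estimate is computed in three steps.
\begin{enumerate}
\item \textbf{Tabulation.} Form these linear combinations of the data $y$, apply an inverse fast Fourier transform for each table, and subtract the table of $x^0$. This gives approximations $\widetilde Y_{\sigma,p,\ell}$ to the tables of $z=x-x^0$.
\item \textbf{Identification.} Consider a pair $(\sigma,p)$ and a \emph{cell} $(g,q)\in G_\sigma\times\Z_p$. For each $\ell$, let $v_\ell$ maximize $|\widetilde Y_{\sigma,p,\ell}(g,q,v)|$. The primes $\ell$ have product at least $n$, so at most one index $f$ satisfies $t_\sigma(f)\equiv v_\ell\pmod\ell$ for all $\ell$. Find it by Chinese remaindering. If it exists and lies in the cell, meaning that $h_\sigma(f)=g$ and $t_\sigma(f)\equiv q\pmod p$, then $(\sigma,p)$ \emph{reports} the value $\widetilde Y_{\sigma,p,2}(g,q,v_2)$ for $f$. For every index not found in this way, the report of $(\sigma,p)$ is zero.
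\item \textbf{Voting.} Let $u_f$ be the median of the $|\cS|T$ reports for $f$, taken separately in the real and imaginary parts.
\end{enumerate}

\begin{remark}
All our results hold for the Fourier transform on $\Z_{n_1}\times\dots\times\Z_{n_\kappa}$, with $\kappa$ fixed and $n=n_1\cdots n_\kappa$. This covers two- and three-dimensional imaging. Replace $t_\sigma(f)$ by $\sum_i n_1\cdots n_{i-1}[f_i]_{n_i,c_{0,i}}$, which is again a bijection onto $n$ consecutive integers, and use one shift and one window for each coordinate. The function $\e(\alpha t_\sigma(f))$ factors over the coordinates, so the proofs apply with $R+\kappa$ windows in place of $R+1$.
\end{remark}

\section{Recovery in Nearly Linear Time}\label{sec:fast}

Basis Pursuit optimizes over $n$ variables. The estimates of Proposition~\ref{pro:entry} give a much faster method.

\begin{theorem}\label{thm:fast}
Let $y=F_{\Omega_k}x+w$, where $x\in\C^n$ and $w$ are arbitrary. From $y$, a deterministic algorithm computes in $Kk$ operations a $k$-sparse vector $x'$ with
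\begin{equation}\label{eq:fast1}
\|x'-x\|_1\le2\tail_k(x)+\|w\|_2+2n^{-a}\|x\|_1 .
\end{equation}
In $Kk^{3/2}$ operations it computes a $2k$-sparse vector $x''$ with
\begin{equation}\label{eq:fast2}
\|x''-x\|_2\le\frac9{\sqrt k}\big(\tail_k(x)+\|w\|_2+n^{-a}\|x\|_1\big).
\end{equation}
The algorithm needs no prior bound on the signal or on the noise.
\end{theorem}

An estimate at a large scale is accurate, but its exceptional entries may be far off. We control them with the smaller scales, in the spirit of Lepski's method in statistics.

\begin{lemma}\label{lem:combine}
Suppose that at each scale $j$ the vector $u^j$ is within $\tau_j$ of $z$ in all but $j-1$ entries, where $\tau_{2j}\le\tau_j/\sqrt2$. For $j<J$, let $\delta^j$ be $u^{2j}-u^j$ with its $3j$ largest entries set to zero. Then $u=u^1+\sum_{j<J}\delta^j$ satisfies
\[
\|u-z\|_{2k,1}\le32\sum_jj\tau_j,\qquad\|u-z\|_{2k,2}^2\le256\sum_jj\tau_j^2 .
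\]
All sums here are over scales.
\end{lemma}

\begin{proof}
Fewer than $3j$ entries of $u^{2j}-u^j$ exceed $2\tau_j$ in modulus, so $\|\delta^j\|_\infty\le2\tau_j$. Fix a scale $j$. At most $3(j-1)$ indices are set to zero at smaller scales, and at most $j-1$ are exceptional for $u^j$. At any other index $f$ the sum telescopes up to scale $j$, and
\[
|u_f-z_f|\le|u^j_f-z_f|+\sum_{j\le j'<J}|\delta^{j'}_f|\le\tau_j+\frac{2\tau_j}{1-2^{-1/2}}\le8\tau_j .
\]
Thus the $4j$ entries of $u-z$ with ranks $4j-3,\dots,8j-4$ are at most $8\tau_j$ in modulus. These ranges cover all ranks up to $8J-4\ge2k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Let $x^0$ be a $k$-sparse current estimate, initially zero, and let $D$ be as in Proposition~\ref{pro:entry}. Apply that proposition with $s=s_j'$ at every scale, and combine the results by Lemma~\ref{lem:combine} with $\tau_j=D/s_j'$. This costs $Kk$ operations, and $v=x^0+u$ satisfies $\|v-x\|_{2k,1}\le D/4$.

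Let $S$ and $S'$ index the $k$ largest entries of $x$ and of $v$. Since $\|v_{S\setminus S'}\|_1\le\|v_{S'\setminus S}\|_1$,
\begin{align*}
\|x-H_k(v)\|_1&=\|(x-v)_{S'}\|_1+\tail_k(x)+\|x_{S\setminus S'}\|_1-\|x_{S'\setminus S}\|_1\\
&\le\tail_k(x)+2\|v-x\|_{2k,1}\\
&\le\tail_k(x)+\tfrac12\big(\|x-x^0\|_1+\|w\|_2+n^{-a}\|x\|_1\big).
\end{align*}
Replace $x^0$ by $H_k(v)$ and repeat. After $aL$ rounds we obtain a vector $x'$ that satisfies \eqref{eq:fast1}.

For \eqref{eq:fast2}, make one more round with $x^0=x'$ and $s=s_j$. It costs $Kk^{3/2}$ operations. By Lemma~\ref{lem:combine}, the resulting $v$ satisfies $\|v-x\|_{2k,2}\le D/\sqrt k$, where now
\[
D\le2\tail_k(x)+2\|w\|_2+3n^{-a}\|x\|_1 .
\]
Put $x''=H_{2k}(v)$, and let $S$ and $S'$ index the $2k$ largest entries of $x$ and of $v$. From $\|v_{S\setminus S'}\|_2\le\|v_{S'\setminus S}\|_2$ we get $\|x_{S\setminus S'}\|_2\le\|x_{S^c}\|_2+2D/\sqrt k$. Therefore
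\[
\|x-x''\|_2\le\|(x-v)_{S'}\|_2+\|x_{S\setminus S'}\|_2+\|x_{S^c}\|_2\le3D/\sqrt k+2\|x_{S^c}\|_2 .
\]
Finally $\|x_{S^c}\|_2^2\le x_{(2k)}\tail_k(x)\le\tail_k(x)^2/k$, and \eqref{eq:fast2} follows.
\end{proof}

\section{Conclusions}\label{sec:conclusions}

We constructed Fourier sampling patterns of nearly linear size with a proved guarantee for every signal, together with a recovery algorithm of nearly linear cost. Thus neither randomness nor a quadratic number of samples is needed for stable sparse recovery from Fourier data.

The results are asymptotic. The constants in $K$ are far too large for practical signal lengths, so we report no numerical experiments, and for $k$ below $K$ the earlier quadratic bounds may be better. We also do not impose the continuity constraints of a physical MRI trajectory. It remains open whether $K$ can be replaced by a power of $\log n$, as it can for random patterns.

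\section{Appendix: Proofs}\label{sec:proofs}

We use repeatedly that a nonzero integer of absolute value less than $n$ has at most $L-1$ prime factors.

\subsection{Proof of Lemma~\ref{lem:dense}}\label{pf:dense}

Put $b=500\lambda^2$, $N=2^b$, $P=NL^3\le2^{2b}$ and $\tau=L^5/N$. The point masses of $X$ are at most $2^{-8bd}\le P^{-4d}$. For $t$ in the support of $X$, define
\[
\pi_i(\zeta,t)=\PP\big(X\equiv t\ (\mathrm{mod}\ p_i)\ \big|\ X\equiv t\ (\mathrm{mod}\ p_1\cdots p_{i-1})\big),
\]
where $p_i=p_i(\zeta)$. We claim that for each $i$, with $\zeta$ uniform and independent of $X$,
\begin{equation}\label{eq:predict}
\PP\big(\pi_i(\zeta,X)>\tau\big)\le2L^{-2}.
\end{equation}

Fix the bits outside $I_i$, and let $M$ be as in $(\ast)$. The array $\zeta$ is then determined by $p=p_i\in\cP_i$. The prime $p$ and the class $c$ of $t$ modulo $M$ determine the event on which $\pi_i$ is conditioned. So for $t$ in the class $c$, the inequality $\pi_i(\zeta,t)>\tau$ says that $t\bmod p$ lies in a set $Z_{c,p}$ of at most $1/\tau$ residues.

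The classes $c$ of probability less than $NP^{-4d}$ have total probability at most $MNP^{-4d}\le N/P\le L^{-2}$. For any other class $c$, let $X_c$ and $X_c'$ be independent copies of $X$ conditioned on $c$. Their point masses are at most $1/N$. Averaging over the $N$ primes of $\cP_i$ gives
\[
\E_p\,\PP\big(X_c\equiv X_c'\ (\mathrm{mod}\ p)\big)\le\frac1N+\frac{L-1}N=\frac LN .
\]
By the Cauchy--Schwarz inequality,
\[
\E_p\,\PP(X_c\bmod p\in Z_{c,p})\le\Big(\frac1\tau\cdot\frac LN\Big)^{1/2}=L^{-2}.
\]
This proves \eqref{eq:predict}.

Call a class modulo $Q$ good if $\pi_i\le\tau$ on it for every $i$. By \eqref{eq:predict} and $d\le L$, the other classes have total probability at most $2/L$ on average. By the chain rule, a good class has probability at most
\[
\tau^d\le(\tau P)^d/Q=L^{8d}/Q\le2^{8\lambda d}/Q .
\]
Spread the mass of the other classes uniformly over $\Z_Q$. The resulting distribution has point masses at most $(2^{8\lambda d}+1)/Q\le2^{9\lambda d}/Q$. \qed

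\subsection{Proof of Lemma~\ref{lem:uniform}}\label{pf:uniform}

Here each pool has $N=2^{6\lambda}\ge L^6$ primes, all at most $P\le2^{9\lambda}$. Write $X_i=X\bmod p_i(\zeta)$. Let $\Delta_i(\zeta)$ be the distance between the laws of $(X_1,\dots,X_i)$ and $(X_1,\dots,X_{i-1},U)$, where $U$ is independent and uniform on $\Z_{p_i}$. Replace the coordinates by uniform ones in turn, starting with the last. By the triangle inequality and the Chinese remainder theorem, $X\bmod Q'$ is within $\sum_{i\le r}\Delta_i(\zeta)$ of uniform. It therefore suffices to prove
\begin{equation}\label{eq:hybrid}
\E_\zeta\,\Delta_i(\zeta)\le2r/\sqrt N ,
\end{equation}
because $2r^2/\sqrt N\le2/L$.

Fix the bits outside $I_i$, so that $\zeta$ is determined by $p\in\cP_i$, and let $M\le2^{27\lambda r}$ be as in $(\ast)$. Take an event that attains the distance $\Delta_i(\zeta)$, and subtract from its indicator function its average over the last coordinate. This gives a function $g_p:\Z\to[-1,1]$ with $\E g_p(X)=\Delta_i(\zeta)$. The value $g_p(t)$ depends only on the pair $(t\bmod M,\ t\bmod p)$, and for each value of the first coordinate it has mean zero in the second. Put $\Phi=\sum_{p\in\cP_i}g_p$. We must show that $\E\Phi(X)\le2r\sqrt N$.

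Let $W$ be uniform on the $Q$ consecutive integers in the statement, and expand $\E\Phi(W)^{2r}$ as a sum over $2r$-tuples of primes. A tuple in which no prime occurs exactly once contains at most $r$ distinct primes. There are at most $N^rr^{2r}$ such tuples, and each contributes at most $1$.

For any other tuple, the product of the $2r$ functions has a period of at most $MP^{2r}\le2^{45\lambda r}$. Its mean over a period is zero, as one sees by the Chinese remainder theorem on averaging first over the residue modulo a prime that occurs once. The contribution of the tuple is thus at most
\[
2^{45\lambda r}/Q\le2^{-9\lambda r}\le N^{-r}
\]
in absolute value. There are at most $N^{2r}$ such tuples. Altogether $\E\Phi(W)^{2r}\le2N^rr^{2r}$.

The law of $X$ is at most $2^r$ times that of $W$. Hence
\[
\E\Phi(X)\le\big(\E\Phi(X)^{2r}\big)^{1/2r}\le\big(2^{r+1}N^rr^{2r}\big)^{1/2r}\le2r\sqrt N ,
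\]
which proves \eqref{eq:hybrid}. \qed

\subsection{Proof of Theorem~\ref{thm:hash}}\label{pf:hash}

\begin{enumerate}
\item The size bounds of Section~\ref{sec:moduli} give $2^{54\lambda^2d_\nu}\le B_\nu\le2^{81\lambda^2d_\nu}$. Also $4000\lambda^2d_\nu\le\log_2j_\nu\le8000\lambda^2d_\nu$. Hence $j_\nu^{1/150}\le B_\nu\le j_\nu^{1/40}$, and so $1\le j_{\nu+1}\le j_\nu^{149/150}$. Since $\log_2j\le L$, there are $R\le150\lambda$ stages. We also have $9\lambda d_\nu\le L$, so all the families used are defined. The number of seeds is
\[
L^{R+1}\,2^{R(500^2\lambda^4+36\lambda^2)}=2^{O(\lambda^5)}\le K.
\]
By \eqref{eq:stages}, $j=j_{R+1}(3L)^RB$, where $1\le j_{R+1}<2^{4000\lambda^2}$. This gives $B\ge j/K$ and $B\le|G_\sigma|\le3^RB\le j$. Sieving for the primes, searching for the sets $I_i$, and evaluating \eqref{eq:hash} each take at most $K$ operations.

\item Fix $t$ and $M$. As $c$ runs over the $L$ shifts, the points $[t]_{M,c}/M-c$ form a grid of spacing $1/L$ in $[0,1)$. So $\varphi_{M,c}(t)\ne1$ for at most two shifts. In \eqref{eq:hash}, the shift of each window is independent of its modulus and its argument. Therefore $\psi_\sigma(f)\ne1$ for at most a fraction $2(R+1)/L\le1/10$ of the seeds.

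\item Fix all the shifts, and identify $\Z_n$ with $n$ consecutive integers through $t_\sigma$. Write $h_\nu$ for the $\nu$th coordinate of $h_\sigma$. Let $X$ be any random index with point masses at most $1/j_\nu$. Lemma~\ref{lem:dense} applies with $d=d_\nu$. The map $t\mapsto[t]_{Q_\nu,c_\nu}$ identifies $\Z_{Q_\nu}$ with $Q_\nu$ consecutive integers, and for $r=9\lambda d_\nu$ we have
\[
Q_\nu\ge2^{500\lambda^2d_\nu}\ge2^{54\lambda r}.
\]
So Lemma~\ref{lem:uniform} applies to the distribution provided by Lemma~\ref{lem:dense}. It follows that $h_\nu(X)$ is within $4/L$ of uniform, on average over $Q_\nu$ and $Q_\nu'$.

We show by downward induction on $\nu$ that, for every such $X$, the tuple $(h_\nu(X),\dots,h_R(X))$ is on average within $5(R-\nu+1)/L$ of uniform. This is trivial for $\nu=R+1$. For the inductive step, fix the moduli of stage $\nu$. The function $h_\nu$ takes at most $3B_\nu$ values, so the values of probability less than $1/(3LB_\nu)$ have total probability at most $1/L$. Conditioned on any other value, $X$ has point masses at most $3LB_\nu/j_\nu=1/j_{\nu+1}$. The later moduli are independent of those of stage $\nu$, so the induction hypothesis applies to this conditional law. Thus replacing the later coordinates by independent uniform ones costs at most $1/L+5(R-\nu)/L$ on average. Replacing $h_\nu(X)$ costs a further $4/L$. This completes the induction, and the case $\nu=1$ gives the bound $5R/L\le1/10$.

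\item We first treat one window. The Fourier transform $\widehat\varphi(\omega)=\int\varphi(v)\e(-\omega v)\,dv$ is an explicit product, and
\[
|\widehat\varphi(\omega)|\le\min\big\{1,\ (L\mu/(\pi|\omega|))^{\mu}\big\}.
\]
For real $\beta$, the continuous function $\varphi(v)\e(\beta v)$ vanishes at both ends of $[0,1]$. On that interval it equals its absolutely convergent Fourier series $\sum_{\xi\in\Z}\widehat\varphi(\xi-\beta)\e(\xi v)$. The terms with $|\xi-\beta|>L\mu$ contribute at most
\[
2\pi^{-\mu}\Big(1+\frac{L\mu}{\mu-1}\Big)\le2^{-\mu}\le\eta,\qquad\text{where }\eta=n^{-a-4}.
\]
Substitute $v=[t]_{M,c}/M-c$ and $\beta=\theta M$. Since $\e(\xi v)=\e(-\xi c)\e(\xi t/M)$, we obtain, for every real $\theta$ and all integers $t$,
\begin{equation}\label{eq:window}
\Big|\varphi_{M,c}(t)\,\e(\theta[t]_{M,c})-\sum_\xi\gamma_\xi\,\e(\xi t/M)\Big|\le\eta ,
\end{equation}
where the sum has at most $V_0=2L\mu+1$ terms and $|\gamma_\xi|\le1$.

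With $t=t_\sigma(f)$, we have $\chi(h_\sigma(f))=\prod_\nu\e(\theta_\nu[t]_{Q_\nu,c_\nu})$, where $\theta_\nu$ is a multiple of $1/Q_\nu'$. Apply \eqref{eq:window} to each of the $R$ factors $\varphi_{Q_\nu,c_\nu}(t)\e(\theta_\nu[t]_{Q_\nu,c_\nu})$, all of which have modulus at most $1$, and expand the product. Up to an error of $(1+\eta)^R-1\le2R\eta$, the function in property 4 becomes a combination of at most $V_0^R$ functions of the form
\[
\varphi_{n,c_0}(f)\,\e(\theta[f]_{n,c_0}),
\]
with coefficients of modulus at most $1$. Now apply \eqref{eq:window} with $M=n$ to each of these. We obtain at most $V=V_0^{R+1}=2^{O(\lambda^2)}$ characters of $\Z_n$, with total error at most $(2R+V)\eta\le n^{-a-3}$. \qed
\end{enumerate}

\subsection{Proof of Proposition~\ref{pro:entry}}\label{pf:entry}

\emph{Length and cost.} Since $j/K\le B\le j\le s$, we have $T\le Ks/j$. By Chebyshev's estimate, $p=O(TL)$ and $\ell=O(L^2)$. There are $|\cS|TL\le Ks/j$ tables, each with $O(jTL^3)\le Ks$ entries. So the pattern has length at most $Ks^2/j$. Listing the pattern, transforming the tables, and processing all cells take $Ks^2/j$ operations. Each nonzero entry of $x^0$ changes one entry of each table, so the subtraction takes $K\|x^0\|_0s/j$ operations. There is at most one nonzero report per cell, and all medians are found by sorting the nonzero reports. If $y=0$ and $x^0=0$, then all reports vanish and $u=0$.

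\smallskip
\emph{Errors in the tables.} Write $\widetilde Y=Y^z+E$ and $E=E'+E''$, where $E'$ comes from $w$ and $E''$ comes from the approximation in property 4 of Theorem~\ref{thm:hash}. Fourier inversion is an average over characters, so every entry of $E''$ has modulus at most $n^{-a-3}\|x\|_1$. Each Fourier coefficient of $E'$ combines its own $V$ entries of $w$, with coefficients of modulus at most $1$. Each table has at least $BT$ entries. The Cauchy--Schwarz inequality and Parseval's identity therefore give, for every $\sigma$,
\begin{equation}\label{eq:parseval}
\sum_{p,\ell}\|E'_{\sigma,p,\ell}\|_2^2\le\frac{V\|w\|_2^2}{BT}.
\end{equation}

\smallskip
\emph{Exceptional indices.} Define the load of a bucket $g\in G_\sigma$ by
\[
\Lambda_\sigma(g)=\frac LT\sum_{f:\,h_\sigma(f)=g}|z_f|+\frac1T\sum_p\max_{\ell,q,v}|E_{\sigma,p,\ell}(g,q,v)| .
\]
By \eqref{eq:parseval} and the Cauchy--Schwarz inequality, the average of $\max_{\ell,q,v}|E'_{\sigma,p,\ell}(g,q,v)|$ over the pairs $(g,p)$, of which there are at least $BT$, is at most $\sqrt V\|w\|_2/(BT)$. So the average load over $G_\sigma$ is at most
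\[
\frac{L\|z\|_1+\sqrt V\|w\|_2}{BT}+n^{-a-3}\|x\|_1\le\frac{D}{600s}=:\Lambda .
\]
Here we used $BT\ge600LVs$ and $600s\le n^3$.

Call a bucket heavy if its load exceeds $20\Lambda$. For each seed, at most $1/20$ of the buckets are heavy. Call $f$ exceptional if $h_\sigma(f)$ is heavy for more than $1/5$ of the seeds. If there were $j$ exceptional indices, then by property 3 a uniformly chosen one would fall in a heavy bucket with probability at most $1/20+1/10<1/5$, a contradiction. Hence at most $j-1$ indices are exceptional.

\smallskip
\emph{Accuracy of a report.} Fix an index $f$ and a pair $(\sigma,p)$, and let $(g,q)$ be the cell of $f$. Put
\[
\Delta=\sum_{f'\ne f\text{ in the cell}}|z_{f'}|+\max_{\ell,v}|E_{\sigma,p,\ell}(g,q,v)| .
\]
Suppose that $\psi_\sigma(f)=1$. Then $\widetilde Y_{\sigma,p,\ell}(g,q,v)$ is within $\Delta$ of $z_f$ when $v\equiv t_\sigma(f)\pmod\ell$, and within $\Delta$ of zero otherwise. If $f$ is found in the identification step, its report is therefore within $\Delta$ of $z_f$. If $|z_f|>2\Delta$, the correct $v$ is the unique maximizer for every $\ell$, so $f$ is found. If $f$ is not found, its report is zero and $|z_f|\le2\Delta$. In all cases the report is within $2\Delta$ of $z_f$.

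\smallskip
\emph{The vote.} Another index in the bucket of $f$ shares its cell for fewer than $L$ of the $T$ primes $p$. Hence, for each $\sigma$, the average of $\Delta$ over $p$ is at most $\Lambda_\sigma(h_\sigma(f))$. Let $f$ be nonexceptional and choose $(\sigma,p)$ uniformly. The bucket of $f$ is heavy with probability at most $1/5$. By property 2, $\psi_\sigma(f)\ne1$ with probability at most $1/10$. By Markov's inequality, the probability that the bucket is not heavy and $\Delta>200\Lambda$ is at most $1/10$. So at least $3/5$ of the reports for $f$ are within $400\Lambda$ of $z_f$. Taking medians of the real and imaginary parts gives
\[
|u_f-z_f|\le400\sqrt2\,\Lambda\le D/s ,
\]
as required. \qed

\end{document}
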